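\documentclass[a4paper,10pt,leqno]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Spectral convergence of Hodge Laplacians on random
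Vietoris--Rips and \v{C}ech complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.}
The combinatorial Hodge Laplacians of a complex built on a random sample of a
manifold serve as substitutes for the Laplacians on differential forms. In degree
zero, spectral convergence of graph Laplacians justifies this practice. We prove
spectral convergence in every degree, for the unweighted Vietoris--Rips and
\v{C}ech complexes. The compact manifold may have a boundary, the sampling density
need only be bounded above and below, and the mean vertex degree may be as small
as a constant times $\log n$. For $n$ points drawn from a smooth density on a
closed manifold of dimension $m\ge2$ and connected at scale $\eps$, the eigenvalue
error is of order $\eps^2+(n\eps^m)^{-1}$ in probability. This gives the rate
$n^{-2/(m+2)}$. The proof treats the complex as a microstructure and rests on a
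localized regular decomposition of its cochains.
\end{abstract}

\section{Introduction}

A point cloud determines a simplicial complex in which nearby points span
simplices. The Hodge Laplacians of this complex \cite{Eck,Lim} are sparse matrices
that are used to detect topology and to analyze flows on data. If the points are
sampled from a manifold, one expects the low eigenvalues, suitably rescaled, to
converge to those of the Laplacian on differential forms. In positive degree there
are three obstacles.
1.\ The complex is not a triangulation. Its simplices overlap, may be arbitrarily
flat, and occur in dimensions far above that of the manifold.
2.\ The coboundary operator has a very large kernel. As with the curl operator, a
bound on the energy then gives no compactness, and consistency on smooth fields
does not exclude spurious eigenvalues.
3.\ On sparse complexes even pointwise consistency fails, because the sampling
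noise in the discrete Laplacian of a smooth field is unbounded.

Degree zero is well understood \cite{BN,BIK,GGHS,CGT}. The best eigenvalue rate on
$m$-dimensional manifolds that we know of is $n^{-2/(m+4)}$ up to logarithms
\cite{CW22,GLV}. Very sparse graphs in Euclidean domains are treated by stochastic
homogenization in \cite{AV}. In higher degree, the homology of the manifold is
known to be recovered \cite{Lat,NSW}, which identifies the dimension of the kernel.
Dodziuk and Patodi \cite{DP} proved convergence of eigenvalues on triangulations
with the inner product of Whitney forms, and Mantuano \cite{Man} compared the two
spectra up to constant factors for complexes built on nets. A continuum version of
the combinatorial theory is developed in \cite{BSSS}. Other estimators are based on
connection Laplacians \cite{SW} or on scalar eigenfunctions \cite{BG}. The closest
works are by Chen, Meil\u{a} and Kevrekidis \cite{CMK} and by Lerch and Wahl
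\cite{LW}. The first proves consistency results for a weighted Laplacian on edges,
which are spectral for the part inherited from the graph Laplacian. The second
proves, in all degrees, that empirical Dirichlet forms converge on smooth test
fields. To our knowledge, convergence of the positive spectrum in degrees $k\ge1$
has remained open.

We settle this problem for the two standard complexes. In every degree, the kernel
has the right dimension, the positive eigenvalues and their eigenvectors converge,
and there are no spurious eigenvalues (Theorem~\ref{thm:main}). It suffices that
the mean vertex degree exceeds a constant times $\log n$, the order at which the
underlying graph becomes connected. For smooth densities on closed manifolds we
obtain the eigenvalue rate $n^{-2/(m+2)}$ in probability, which improves the rate
quoted above already for graphs.

The method comes from the numerical homogenization of $\mathbf H(\curl)$-problems
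by Gallistl, Henning and Verf\"urth \cite{GHV}. They extract the coarse part of a
field with a local interpolation operator that commutes with the derivatives. In
the spirit of Sch\"oberl \cite{Sch}, they write the remainder as a small field plus
the gradient of a small potential. The remainder is therefore negligible in a dual
norm, however rough the medium is. We let the random complex play the role of the
medium and the de Rham complex that of the coarse space. The main new step is such
a decomposition for cochains on Vietoris--Rips and \v{C}ech complexes, with bounds
independent of the number of neighbors. We also use two classical devices: the
passage from cochains to forms by a partition of unity \cite{Weil,Whi}, and
mollification before integration over simplices, as in \cite{ChW}.

Section~\ref{sec:model} defines the operators, and Section~\ref{sec:motivation}
explains the strategy. The interpolation operators and the decomposition are
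constructed in Section~\ref{sec:interpolation} and lead to the corrector estimate
of Section~\ref{sec:corrector}. Section~\ref{sec:spectral} contains the main
theorem. The probabilistic estimates are proved in Section~\ref{sec:consistency}.

We write $a\lesssim b$ or $a=O(b)$ for bounds whose constants do not depend on $n$,
$\eps$ or the sample, and $a\approx b$ if $a\lesssim b\lesssim a$. Balls $B(y,r)$
are closed Euclidean balls.

\section{Model problem}\label{sec:model}

\begin{assumption}\label{ass}
$M\subset\R^D$ is a compact smooth submanifold of dimension $m\ge2$ with smooth,
possibly empty, boundary. The points of $X=\{X_1,\dots,X_n\}$ are independent and
have a density $\rho$ with respect to the volume on $M$. The functions $\rho$ and
$1/\rho$ are measurable and bounded.
\end{assumption}

For a finite set $\sigma\subset\R^D$, let $\ell(\sigma)$ be either its diameter or
the diameter of the smallest ball containing it. Then
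\[
 \CK:=\{\sigma\subset X:\ \ell(\sigma)\le\eps\}
\]
is the Vietoris--Rips complex or the \v{C}ech complex, respectively. In the second
case, $\ell(\sigma)^2$ is the maximum of $4\sum_{i<j}t_it_j|x_i-x_j|^2$ over all
barycentric weights $t$. In both cases, therefore, $\ell$ is a nondecreasing and
$1$-homogeneous function of the pairwise distances, and it is at least the
diameter. The mean vertex degree is of order
\[
 N:=n\eps^m .
\]

Let $\Sigma_k$ be the set of ordered tuples $(x_0,\dots,x_k)$ of distinct points
that form a simplex of $\CK$. The space $C^k$ consists of the alternating real
functions on $\Sigma_k$, extended by zero to tuples with a repeated entry. The
coboundary is
$\delta c(x_0,\dots,x_{k+1})=\sum_i(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{k+1})$.
All simplices of one dimension receive the same weight:
\begin{equation}\label{eq:weights}
 (c,c'):=w_k\sum_{\sigma\in\Sigma_k}c(\sigma)c'(\sigma),\qquad
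 w_k:=\frac{1}{a_k\,n(n-1)\cdots(n-k)\,\eps^{k(m+2)}}
 \approx\frac{\eps^{m-2k}}{N^{k+1}} .
\end{equation}
Here $a_k:=1$ for $k=0$ and for $k>m$, and otherwise
\[
 a_k:=\frac1{(k!)^2}\int_{\{z_1,\dots,z_k\in\R^m:\ \ell(0,z_1,\dots,z_k)\le1\}}
 \det\bigl((z_i)_j\bigr)_{i,j\le k}^2\,dz .
\]
With the adjoint $\delta^*$, the discrete Hodge Laplacian on $C^k$ is
$\Delta_n^k:=\delta^*\delta+\delta\delta^*$. We denote the positive eigenvalues of
$\delta^*\delta$ on $C^k$ by $\lambda^k_{n,1}\le\lambda^k_{n,2}\le\dots$. If $B_k$
is the signed incidence matrix of $\delta:C^k\to C^{k+1}$, then
\begin{equation}\label{eq:matrix}
 \delta^*\delta=\frac{(k+2)\,a_k}{a_{k+1}(n-k-1)\,\eps^{m+2}}\;B_k^\top B_k .
\end{equation}

On the space $L^2\Lambda^k$ of square integrable $k$-forms on $M$ we use
\[
 \langle u,v\rangle:=\int_M u\cdot v\;\rho^{k+1}.
\]
The norms of both inner products are written $\|\cdot\|$. The exterior derivative
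$\D$ has the domain $H\Lambda^k:=\{u\in L^2\Lambda^k:\D u\in L^2\Lambda^{k+1}\}$,
and $\Delta^k:=\D^*\D+\D\D^*$. For constant $\rho$, this is $\rho$ times the usual
Hodge Laplacian with absolute boundary conditions.

We use the following standard facts \cite{AFW,Schw}. Smooth forms are dense in
$H\Lambda^k$. The range of $\D$ is closed, and $\D$ has a compact inverse on the
orthogonal complement of its kernel. These properties do not depend on the choice
among equivalent inner products. The space $\CH^k:=\ker\Delta^k$ represents the de
Rham cohomology, so its dimension is the Betti number $b_k(M)$. For $k<m$, the
operator $\D^*\D$ on $k$-forms has positive eigenvalues
$\lambda^k_1\le\lambda^k_2\le\dots\to\infty$, and its eigenforms give an
orthonormal basis of $(\ker\D)^\perp$. If $\rho$ is smooth, then these eigenforms
and the elements of $\CH^k$ are smooth up to the boundary.

The problem is to decide whether $\lambda^k_{n,j}\to\lambda^k_j$.

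\section{Motivation of the approach}\label{sec:motivation}

This section is informal and is not used in the proofs. Let $R\omega$ be the
cochain obtained by integrating a form $\omega$ over the simplices. The weights
\eqref{eq:weights} are chosen so that $R$ is almost isometric on smooth forms, and
$\delta R=R\D$. However, the positive eigenvalues are governed by the quotient
\[
 \|\delta c\|^2\big/\dist(c,\ker\delta)^2 .
\]
We must therefore know that $R\omega$ is almost orthogonal to $\ker\delta$ when
$\omega$ is orthogonal to $\ker\D$. We must also know that no oscillating cochain
makes the quotient small. Both statements concern all cochains, not only smooth
ones.

In \cite[Lemmas 4.2 and 5.3]{GHV}, the interpolation error of an arbitrary field on
a mesh of size $h$ is written as $z+\nabla\theta$, where $z$ and $\theta$ are
$O(h)$ in $L^2$. Tested against a field $f$, the error is then of order
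$h(\|f\|+\|\operatorname{div}f\|)$. Accordingly, we look for a commuting map $W$
from cochains to forms such that
\[
 c-RWc=z+\delta\theta,\qquad
 \|z\|\lesssim\eps\|\delta c\|,\qquad \|\theta\|\lesssim\eps\|c\| .
\]
We shall test with $f=R\omega$. Its divergence $\delta^*R\omega$ has a bounded
mean, by a reflection symmetry, and fluctuations of size $\eps^{-1}N^{-1/2}$.
These are huge when $N\approx\log n$, but the factor $\eps$ in the bound for
$\theta$ reduces them to $N^{-1/2}$. The eigenvalues feel only the square of this
quantity.

\section{Interpolation operators and regular decomposition}
\label{sec:interpolation}

Fix an integer $K\ge1$ and put
\[
 t_0:=\frac1{2K+2},\qquad \gamma:=\frac{t_0}{32}.
\]
From now on $\eps$ is sufficiently small, $N$ is sufficiently large, and constants
may depend on $K$. Let $\CG$ be the event that
\begin{equation}\label{eq:good}
 \#\bigl(X\cap B(y,\gamma\eps/2)\bigr)\ge c_1N
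 \quad\text{and}\quad
 \#\bigl(X\cap B(y,4\eps)\bigr)\le C_1N\qquad\text{for all }y\in M .
\end{equation}
Take a $\gamma\eps/4$-net of $M$ with $O(\eps^{-m})=O(n)$ points, and apply
Chernoff's bound to the balls of radii $\gamma\eps/4$ and $5\eps$ around them. This
gives constants $c_1,C_1,C_*>0$ such that
\begin{equation}\label{eq:probG}
 \mathbb P(\CG)\ge1-1/n\qquad\text{if }N\ge C_*\log n .
\end{equation}
Nothing but \eqref{eq:good} is used about the sample in this section.

\medskip\noindent\textbf{From forms to cochains.}
Extend $M$ across its boundary to a submanifold $\widetilde M$, and let $\pi$ be
the nearest point projection onto $\widetilde M$, defined near $M$. If
$\partial M=\emptyset$, put $\Phi:=\mathrm{id}$. Otherwise, let $\Phi$ be the flow
for time $4\gamma\eps$ of a fixed compactly supported vector field on
$\widetilde M$ that has length at most one and is the inner unit normal on
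$\partial M$. For $\sigma=(x_0,\dots,x_k)$ with $\ell(\sigma)\le\eps$ and $t$ in
the standard simplex $S^k$, set
\[
 \sigma(t):=\sum_it_ix_i,\qquad
 y_\sigma(t,\xi):=\Phi\bigl(\pi(\sigma(t)+\xi)\bigr),\qquad |\xi|\le\gamma\eps .
\]
Since $\dist(\sigma(t),M)\lesssim\eps^2$, the point $\pi(\sigma(t)+\xi)$ lies
within $3\gamma\eps$ of both $\sigma(t)$ and $M$. Hence
\begin{equation}\label{eq:ynear}
 y_\sigma(t,\xi)\in M,\qquad |y_\sigma(t,\xi)-\sigma(t)|\le7\gamma\eps .
\end{equation}
Let $\varphi$ be a smooth radial probability density supported in
$B(0,\gamma)\subset\R^D$, and let
$\varphi_\eps(\xi):=\eps^{-D}\varphi(\xi/\eps)$. For a $k$-form $u$ we define
\begin{equation}\label{eq:R}
 Ru(\sigma):=\int_{\R^D}\varphi_\eps(\xi)\int_{S^k}y_\sigma(\cdot,\xi)^*u\;d\xi .
\end{equation}

\medskip\noindent\textbf{From cochains to forms.}
Let $p=(p_x)_{x\in X}$ be smooth functions with sum one on a manifold with corners.
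We call $p$ \emph{admissible} if, at each point, those $x$ for which the point lies
in the support of $p_x$ form a simplex of $\CK$. For $c\in C^k$ put
\[
 c[p]:=\sum_{(x_0,\dots,x_k)\in\Sigma_k}c(x_0,\dots,x_k)\,
 p_{x_0}\,\D p_{x_1}\wedge\dots\wedge\D p_{x_k}.
\]
Locally, all contributing points lie in one simplex. Inserting the definition of
$\delta c$ and using $\sum_xp_x=1$ and $\sum_x\D p_x=0$, we find
\begin{equation}\label{eq:whitney}
 \D\bigl(c[p]\bigr)=(\delta c)[p].
\end{equation}
Choose a smooth $g:[0,\infty)\to[0,1]$ that equals one on $[0,\gamma/2]$ and
vanishes on $[\gamma,\infty)$. On $\CG$ the functions
\[
 \psi_x(y):=\frac{g(|y-x|/\eps)}{\sum_{x'\in X}g(|y-x'|/\eps)},\qquad y\in M,
\]
form an admissible family with $\psi_x+\eps|\D\psi_x|\lesssim1/N$. We define
$Wc:=c[\psi]$.

\begin{proposition}\label{prop:stable}
On $\CG$ and in all degrees $k\le K$,
\[
 \|Ru\|\lesssim\|u\|,\qquad \|Wc\|\lesssim\|c\|,\qquad
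 \|\delta c\|\lesssim\eps^{-1}\|c\| .
\]
Moreover, $\D W=W\delta$, and $\delta Ru=R\D u$ for $u\in H\Lambda^k$.
\end{proposition}

\begin{proof}
Substitute $q=\sigma(t)+\xi$ in \eqref{eq:R}. The edges of $\sigma$ have length at
most $\eps$, and the fibers of the submersion $\Phi\circ\pi$ meet
$B(\sigma(t),\gamma\eps)$ in sets of measure $O(\eps^{D-m})$. Thus
\[
 |Ru(\sigma)|\lesssim\eps^{k-m}\int_{M\cap B(x_0,2\eps)}|u|,\qquad\text{so}\qquad
 |Ru(\sigma)|^2\lesssim\eps^{2k-m}\int_{M\cap B(x_0,2\eps)}|u|^2 .
\]
Each $y\in M$ lies in $B(x_0,2\eps)$ for $O(N^{k+1})$ simplices. By
\eqref{eq:weights}, the first bound follows. Next, $Wc(y)$ is a sum of
$O(N^{k+1})$ terms, so
\[
 |Wc(y)|^2\lesssim\eps^{-2k}N^{-k-1}
 \sum_{\sigma\in\Sigma_k,\ \sigma\subset B(y,\gamma\eps)}c(\sigma)^2 .
\]
Integration over $y$ gives the second bound. The third holds because a $k$-simplex
has $O(N)$ cofaces and $w_{k+1}/w_k\approx(N\eps^2)^{-1}$. The commutation
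relations follow from \eqref{eq:whitney}, Stokes' theorem and density.
\end{proof}

We want to deform each simplex into its image under $\psi$. The direct linear
homotopy leaves $\CK$, since a sample point near one vertex may be too far from
another vertex. The next lemma shows that it suffices to switch off the vertices
of small barycentric weight.

\begin{lemma}\label{lem:geometry}
Let $\sigma=(x_0,\dots,x_k)$ satisfy $\ell(\sigma)\le\eps$, and let $t\in S^k$.
Every finite subset $\tau$ of $\{x_i:t_i\ge t_0\}\cup B(\sigma(t),t_0\eps/4)$
satisfies $\ell(\tau)\le\eps$.
\end{lemma}

\begin{proof}
Scale to $\eps=1$ and write $q=\sigma(t)$. If $\ell$ is the diameter, the claim
follows from $|q-x_i|\le1-t_i$. In the other case, let $\sigma\subset B(o,1/2)$. If
$|x_i-q|\le1/2$ whenever $t_i\ge t_0$, then $\tau\subset B(q,1/2)$. If not, then
\[
 |q-o|^2=\sum_it_i|x_i-o|^2-\sum_it_i|x_i-q|^2\le\frac{1-t_0}4 .
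\]
Hence $|q-o|\le1/2-t_0/4$, and $\tau\subset B(o,1/2)$.
\end{proof}

\begin{lemma}[Localized regular decomposition]\label{lem:decomposition}
On $\CG$ there are linear maps $H:C^k\to C^{k-1}$, $k\le K+1$, with $H=0$ on $C^0$
and $\|Hc\|\lesssim\eps\|c\|$, such that
\begin{equation}\label{eq:decomposition}
 c-RWc=H\delta c+\delta Hc\qquad\text{for all }c\in C^k,\ k\le K .
\end{equation}
The value $Hc(\sigma)$ depends only on the values of $c$ within distance $2\eps$ of
$\sigma$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function that vanishes on $(-\infty,t_0]$ and is positive
elsewhere. For $t\in S^l$ with $l\le K$, put
$\theta_i(t):=\chi(t_i)/\sum_{i'}\chi(t_{i'})$. The denominator is positive because
some $t_{i'}$ is at least $2t_0$. For $\sigma\in\Sigma_l$ and
$|\xi|\le\gamma\eps$, define on $[0,1]\times S^l$
\[
 p^{\sigma,\xi}_x(s,t):=(1-s)\sum_{i=0}^l\theta_i(t)\one_{\{x=x_i\}}
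 +s\,\psi_x\bigl(y_\sigma(t,\xi)\bigr).
\]
If $(s,t)$ lies in the support of this function, then either $x=x_i$ with
$t_i\ge t_0$, or $|x-\sigma(t)|\le8\gamma\eps=t_0\eps/4$ by \eqref{eq:ynear}. By
Lemma~\ref{lem:geometry}, the family $p^{\sigma,\xi}$ is admissible. Its
restriction to $\{t_i=0\}$ is the family of the corresponding face of $\sigma$. For
$c\in C^k$ and $\sigma\in\Sigma_{k-1}$ we set
\[
 Hc(\sigma):=-\int_{\R^D}\varphi_\eps(\xi)
 \int_{[0,1]\times S^{k-1}}c[p^{\sigma,\xi}]\;d\xi .
\]
This is alternating in $\sigma$.

Now let $\sigma\in\Sigma_k$. We apply Stokes' theorem to $c[p^{\sigma,\xi}]$ on
$[0,1]\times S^k$, whose boundary is
$\{1\}\times S^k-\{0\}\times S^k-[0,1]\times\partial S^k$, and average over $\xi$.
By \eqref{eq:whitney}, the interior integral is $-H\delta c(\sigma)$. The top face
gives $RWc(\sigma)$, and the lateral faces contribute $\delta Hc(\sigma)$. On the
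bottom face, $c[p^{\sigma,\xi}]$ is $c(\sigma)$ times the pullback under $\theta$
of the volume form of total mass one on $S^k$. The map $\theta$ sends every face of
$S^k$ into itself, so it has degree one, and the integral equals $c(\sigma)$.
Altogether $-H\delta c=RWc-c+\delta Hc$, which is \eqref{eq:decomposition}.

For the bound, let $\sigma=(x_0,\dots,x_{k-1})$. Put $q_\sigma(x):=1$ for
$x\in\sigma$, and $q_\sigma(x):=N^{-1}\one_{\{|x-x_0|\le2\eps\}}$ otherwise. Since
$|\partial_ty_\sigma|\lesssim\eps$, the function $p_x^{\sigma,\xi}$ and its first
derivatives in $(s,t)$ are $O(q_\sigma(x))$. Therefore
\[
 |Hc(\sigma)|\lesssim\sum_{\tau\in\Sigma_k}A_{\sigma\tau}|c(\tau)|,\qquad
 A_{\sigma\tau}:=\prod_{x\in\tau}q_\sigma(x).
\]
The row sums of $A$ are at most $(\sum_xq_\sigma(x))^{k+1}\lesssim1$. Fix $\tau$.
If $A_{\sigma\tau}\ne0$, then $\sigma$ lies within $3\eps$ of the first vertex of
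$\tau$. There are $O(N^{k-l})$ such $\sigma$ that share exactly $l$ vertices with
$\tau$, and for them $A_{\sigma\tau}=N^{-(k+1-l)}$. So the column sums are
$O(1/N)$. The Schur test gives
$\sum_\sigma Hc(\sigma)^2\lesssim N^{-1}\sum_\tau c(\tau)^2$, and
$w_{k-1}/w_k\approx N\eps^2$ completes the proof.
\end{proof}

\section{The corrector estimate}\label{sec:corrector}

We regard $Wc$ as the coarse part of $c$ and $c-RWc$ as its corrector. Let $R^*$ be
the adjoint of $R$. For $\omega\in L^2\Lambda^k$ we introduce the seminorm
\[
 r(\omega):=\|R^*R\omega-\omega\|+\eps\|\delta^*R\omega\|+\eps\|\omega\|,
\]
where the middle term is absent for $k=0$. It involves neither $W$ nor $H$.

\begin{lemma}[Corrector estimate]\label{lem:corrector}
On $\CG$, all $c\in C^k$ and $\omega\in L^2\Lambda^k$ with $k\le K$ satisfy
\begin{equation}\label{eq:corrector}
 \bigl|(c,R\omega)-\langle Wc,\omega\rangle\bigr|
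 \lesssim r(\omega)\bigl(\|c\|+\|\delta c\|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:decomposition},
\[
 (c,R\omega)-\langle Wc,\omega\rangle
 =\langle Wc,R^*R\omega-\omega\rangle+(Hc,\delta^*R\omega)+(H\delta c,R\omega).
\]
Now use the bounds for $W$, $H$ and $R$.
\end{proof}

An estimate for all cochains is thus reduced to the size of $r(\omega)$ for a
single form. We set
\[
 e_n:=\begin{cases}
 \eps^2+(n\eps^m)^{-1}&\text{if }\partial M=\emptyset,\\
 \eps+(n\eps^m)^{-1}&\text{otherwise.}
 \end{cases}
\]
The following proposition is proved in Section~\ref{sec:consistency}.

\begin{proposition}[Consistency]\label{prop:consistency}
Let $k\le\min\{m,K\}$ and $\omega,\omega'\in L^2\Lambda^k$. Then
\[
 \E\Bigl[\one_\CG\Bigl(r(\omega)^2
 +\bigl|(R\omega,R\omega')-\langle\omega,\omega'\rangle\bigr|\Bigr)\Bigr]
 \longrightarrow0\qquad\text{as }\eps\to0,\ N\to\infty .
\]
If $\rho$, $\omega$ and $\omega'$ are smooth, this expectation is $O(e_n)$, with a
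constant that depends on these functions.
\end{proposition}

\section{Spectral convergence}\label{sec:spectral}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and let $\CK$ be the Vietoris--Rips or the \v{C}ech
complex. Fix $k\ge0$ and $j\ge1$, put $K=k+1$, and let $\eps=\eps_n\to0$ with
$n\eps^m\ge C_*\log n$. There are constants $c_0,C>0$ and random variables
$\zeta=\zeta_n$, tending to zero in probability, such that the following statements
hold with probability tending to one.
\begin{enumerate}
\item[(a)] $\dim\ker\Delta_n^k=b_k(M)$, and
$\dist(R\omega,\ker\Delta^k_n)\le C\zeta\|\omega\|$ for all $\omega\in\CH^k$.
\item[(b)] If $k<m$, then
\[
 |\lambda^k_{n,j}-\lambda^k_j|\le C\zeta^2 .
\]
For every eigenform $\omega$ of $\D^*\D$ with eigenvalue $\lambda_j^k$, there is a
linear combination $c$ of eigenvectors of $\delta^*\delta$, belonging to those
$\lambda^k_{n,i}$ for which $\lambda^k_i=\lambda_j^k$, such that
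\[
 \|R\omega-c\|+\|\delta(R\omega-c)\|\le C\zeta\|\omega\| .
\]
\item[(c)] If $k\ge m$, every positive eigenvalue of $\delta^*\delta$ on $C^k$ is
at least $c_0\eps^{-2}$.
\end{enumerate}
If $\rho$ is smooth and $\eta\in(0,1)$ satisfies $e_n\le c_0\eta$, then with
probability at least $1-\eta-1/n$ these statements hold and
$\zeta^2\le Ce_n/\eta$. The constants depend only on $M$, $\rho$, $k$ and $j$.
\end{theorem}

\begin{proof}
We drop the superscript $k$ on the eigenvalues. Let $C_0$ bound $R$, $W$ and
$\eps^{-1}H$ on $\CG$. If $k<m$, let $\omega_1,\omega_2,\dots$ be orthonormal
eigenforms for $\lambda_1,\lambda_2,\dots$, and let $j'$ be the first index with
$\lambda_{j'}>\lambda_j$. Fix $J\ge j'$ such that
\begin{equation}\label{eq:J}
 \lambda_{J+1}\ge16\,C_0^4\,\lambda_{j'},
\end{equation}
and put $E:=\spn\{\omega_1,\dots,\omega_J\}$. If $k\ge m$, put $E:=\{0\}$. Let
$\zeta\ge\eps$ be the smallest number such that
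\begin{equation}\label{eq:zeta}
 r(\omega)\le\zeta\|\omega\|,\qquad
 \bigl|(R\omega,R\omega')-\langle\omega,\omega'\rangle\bigr|
 \le\zeta^2\|\omega\|\|\omega'\|
\end{equation}
whenever $\omega$ and $\omega'$ both lie in one of the finite-dimensional spaces
$E$, $\D E$ and $\CH^k$. Proposition~\ref{prop:consistency}, applied to bases of
these spaces, gives $\E[\one_\CG\zeta^2]\to0$. For smooth $\rho$ it gives
$\E[\one_\CG\zeta^2]\lesssim e_n$. By \eqref{eq:probG} and Markov's inequality, it
remains to prove (a)--(c) when $\CG$ occurs and $\zeta$ is below a fixed small
constant.

\emph{Step 1: the kernel.}
If $\delta c=0$ and $Wc=\D u$, then $c=\delta(Ru+Hc)$ by \eqref{eq:decomposition}.
So $W$ is injective on cohomology, and $\dim\ker\Delta_n^k\le b_k(M)$. Conversely,
let $\omega\in\CH^k$. Then $\delta R\omega=0$, and
$\langle W\delta b,\omega\rangle=0$ for all $b\in C^{k-1}$. Hence
\eqref{eq:corrector} gives $|(\delta b,R\omega)|\lesssim\zeta\|\delta b\|\|\omega\|$.
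Thus $R\omega$ is within $O(\zeta\|\omega\|)$ of $\ker\Delta^k_n$. Since
$\|R\omega\|\ge\|\omega\|/2$, assertion (a) follows.

\emph{Step 2: Poincar\'e inequalities.}
Let $Q$ be the orthogonal projection of $C^k$ onto $(\ker\delta)^\perp$. Given
$c\in C^k$, let $u$ be the component of $Wc$ orthogonal to $\ker\D$. By
\eqref{eq:decomposition}, $\delta c=\delta(Ru+H\delta c)$. Therefore
\begin{equation}\label{eq:poincare}
 \|Qc\|\le C_0\|u\|+C_0\eps\|\delta c\| .
\end{equation}
For $k\ge m$ we have $u=0$, which proves (c). From now on let $k<m$. With
$\beta_i:=\lambda_i^{-1/2}\langle W\delta c,\D\omega_i\rangle$ we have
\[
 \|u\|^2=\sum_i\frac{\beta_i^2}{\lambda_i},\qquad
 \sum_i\beta_i^2=\|W\delta c\|^2\le C_0^2\|\delta c\|^2 .
\]
In particular, $\|Qc\|\lesssim\|\delta c\|$ for all $c$. Consider
\[
 V:=\{c\in C^k:\ (\delta c,\delta R\omega)=0\text{ for all }\omega\in E\}.
\]
For $c\in V$ and $i\le J$, estimate \eqref{eq:corrector} for the pair $\delta c$,
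$\D\omega_i$ gives $|\beta_i|\lesssim\zeta\|\delta c\|$. So \eqref{eq:poincare}
yields $\|Qc\|\le(C_0^2\lambda_{J+1}^{-1/2}+C\zeta)\|\delta c\|$. By \eqref{eq:J}
and the smallness of $\zeta$,
\begin{equation}\label{eq:tail}
 \|Qc\|^2\le\frac{\|\delta c\|^2}{4\lambda_{j'}}\qquad\text{for all }c\in V .
\end{equation}

\emph{Step 3: approximate eigenvectors.}
For $i\le J$ and $c\in C^k$ we have
$\langle W\delta c,\D\omega_i\rangle=\lambda_i\langle Wc,\omega_i\rangle$. Applying
\eqref{eq:corrector} to both sides gives
\begin{equation}\label{eq:quasimode}
 \bigl|(\delta c,\delta R\omega_i)-\lambda_i(c,R\omega_i)\bigr|
 \lesssim\zeta\bigl(\|c\|+\|\delta c\|\bigr).
\end{equation}
Taking $c\in\ker\delta$ shows that $\|R\omega-QR\omega\|\lesssim\zeta\|\omega\|$
for $\omega\in E$. By Pythagoras' theorem and \eqref{eq:zeta},
\begin{equation}\label{eq:diagonal}
 \|QR\omega\|^2=(1+O(\zeta^2))\|\omega\|^2,\qquad
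 \|\delta R\omega\|^2=(1+O(\zeta^2))\|\D\omega\|^2\qquad(\omega\in E).
\end{equation}
Taking $c=Qc'$ with $c'\in V$ in \eqref{eq:quasimode} shows that
\begin{equation}\label{eq:offdiagonal}
 |(Qc',QR\omega)|\lesssim\zeta\|\delta c'\|\|\omega\|
 \qquad(\omega\in E,\ c'\in V).
\end{equation}

\emph{Step 4: eigenvalues.}
The numbers $1/\lambda_{n,i}$ are the decreasingly ordered eigenvalues of the form
$\|Qc\|^2$ on $C^k/\ker\delta$, equipped with the norm $\|\delta c\|$. This space
is the orthogonal sum of the images of $RE$ and $V$, and the first summand has
dimension $J$ by \eqref{eq:diagonal}. Let $i\le j'$. The trial space
$R\spn\{\omega_1,\dots,\omega_i\}$ and \eqref{eq:diagonal} give
$1/\lambda_{n,i}\ge(1-C\zeta^2)/\lambda_i$.

For the reverse bound, consider $c=R\omega+c'$ with
$\omega\in\spn\{\omega_i,\dots,\omega_J\}$ and $c'\in V$. These cochains form a
subspace of codimension $i-1$. By \eqref{eq:tail}, \eqref{eq:diagonal},
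\eqref{eq:offdiagonal} and Young's inequality,
\[
 \|Qc\|^2\le(1+C\zeta^2)\|\omega\|^2+\frac{\|\delta c'\|^2}{2\lambda_{j'}}
 \le\frac{1+C'\zeta^2}{\lambda_i}\bigl(\|\delta R\omega\|^2+\|\delta c'\|^2\bigr)
 =\frac{1+C'\zeta^2}{\lambda_i}\|\delta c\|^2 .
\]
The min-max principle now yields $|\lambda_{n,i}-\lambda_i|\lesssim\zeta^2$ for all
$i\le j'$.

\emph{Step 5: eigenvectors.}
Let $\omega$ be an eigenform for $\lambda_j$. Expand
$R\omega=\sum_\nu\alpha_\nu c_\nu$ in an orthonormal eigenbasis of
$\delta^*\delta$ with eigenvalues $\mu_\nu\ge0$. Let $\sum'$ omit the eigenvalues
$\lambda_{n,i}$ with $\lambda_i=\lambda_j$. By Step 4, the remaining ones satisfy
$|\mu_\nu-\lambda_j|\gtrsim1+\mu_\nu$. Estimate \eqref{eq:quasimode} extends
linearly to $\omega$. Testing it with
$\sum'\operatorname{sign}(\mu_\nu-\lambda_j)\alpha_\nu c_\nu$ gives
$\sum'(1+\mu_\nu)\alpha_\nu^2\lesssim\zeta^2\|\omega\|^2$. This completes (b).
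\end{proof}

The positive spectrum of $\Delta^k_n$ is the union, with multiplicities, of the
sequences $(\lambda_{n,i}^k)_i$ and $(\lambda_{n,i}^{k-1})_i$. The same holds for
$\Delta^k$. We can therefore apply the theorem in degrees $k$ and $k-1$.

\begin{conclusion}\label{con:hodge}
Let $0\le k\le m$. Under the hypotheses of Theorem~\ref{thm:main}, the $j$th
eigenvalue of $\Delta_n^k$ converges in probability to the $j$th eigenvalue of
$\Delta^k$. For smooth $\rho$ the error is $O(e_n)$ in probability. If, in
addition, $\partial M=\emptyset$ and $\eps=n^{-1/(m+2)}$, it is $O(n^{-2/(m+2)})$
in probability.
\end{conclusion}

\begin{remark}
Let $\rho$ be constant and $k<m$. By \eqref{eq:matrix}, the $j$th positive
eigenvalue of the integer matrix $B_k^\top B_k$ is asymptotic to
\[
 \frac{a_{k+1}}{(k+2)\,a_k}\,\frac{n\eps^{m+2}}{\operatorname{vol}(M)}\,\Lambda_j,
\]
where $\Lambda_j$ is the $j$th eigenvalue of the usual Hodge Laplacian on coexact
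$k$-forms. For a smooth bounded domain in $\R^3$ and $k=1$, the $\Lambda_j$ are the
Maxwell eigenvalues of the perfectly conducting cavity.
\end{remark}

\begin{remark}
The order of the condition $n\eps^m\ge C_*\log n$ cannot be lowered in the theorem
as a whole. Below a small multiple of $\log n$ the graph has many isolated vertices
\cite{Pen}, so that (a) fails for $k=0$.
\end{remark}

\section{Proof of the consistency estimates}\label{sec:consistency}

We first collect some local expansions. For $y\in M$, let $P_y$ be the orthogonal
projection onto $T_yM\cong\R^m$. On $\widetilde M\cap B(y,4\eps)$ we use the
coordinates $z=P_y(x-y)$. The volume element is $(1+O(\eps^2))\,dz$, and
$|z-z'|\le|x-x'|\le(1+C\eps^2)|z-z'|$. Hence the conditions
$\ell(x_0,\dots,x_k)\le\eps$ and $\ell(z_0,\dots,z_k)\le\eps$ are equivalent
outside the set
\[
 \CW:=\bigl\{(z_0,\dots,z_k):\ \eps/(1+C\eps^2)<\ell(z_0,\dots,z_k)\le\eps\bigr\}.
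\]
By homogeneity and translation invariance of $\ell$,
\begin{equation}\label{eq:window}
 \text{each section of $\CW$ with one point fixed has measure }O(\eps^{km+2}).
\end{equation}
For constant $k$-forms $\omega,\omega'$ on $\R^m$ and $v=(v_1,\dots,v_k)$,
\begin{equation}\label{eq:moment}
 \frac1{(k!)^2}\int_{\ell(0,v)\le\eps}\omega(v)\,\omega'(v)\,dv
 =a_k\,\eps^{k(m+2)}\,\omega\cdot\omega' .
\end{equation}
Indeed, the domain is invariant under reflections and permutations of the
coordinates of $\R^m$, so the standard basis forms are orthogonal and have the same
norm.

Let $\sigma\subset B(y,3\eps)$ satisfy $\ell(\sigma)\le\eps$, and write
$v_i=z_i-z_0$. For smooth $\omega$, definition \eqref{eq:R} gives
\begin{equation}\label{eq:Rexpansion}
 R\omega(\sigma)=\omega_y(v)/k!+O(\eps^{k+1}).
\end{equation}
For general $u$, substitute $\sigma(t)+\xi=y'+\nu$ in \eqref{eq:R}, where
$y'=\Phi^{-1}(y)$ and $\nu$ is normal to $\widetilde M$ at $y'$. The Jacobian is
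$1+O(\eps)$, and the derivative of $\Phi\circ\pi$ is $P_y+O(\eps)$. Integrating
over $\nu$, we obtain $Ru(\sigma)=\int_MF_\sigma(y)\cdot u(y)\,dy$. The kernel
$F_\sigma(y)$ vanishes unless $\sigma\subset B(y,2\eps)$, and for
$\sigma\subset B(y,3\eps)$ it satisfies
\begin{equation}\label{eq:kernel}
 F_\sigma(y)\cdot u
 =u(v)\int_{S^k}\bar\varphi_\eps\Bigl(\sum_it_iz_i-z_*\Bigr)\,dt
 +O\bigl(\eps^{k+1-m}|u|\bigr).
\end{equation}
Here $z_*=P_y(y'-y)$, the probability density $\bar\varphi_\eps$ is the
$m$-dimensional marginal of $\varphi_\eps$, and $dt$ has total mass $1/k!$.

Finally, let $f$ be a function of $k+1$ points with $|f|\le1$ that vanishes unless
their diameter is at most $\eps$. Let $U$ be its sum over all ordered tuples of
distinct sample points. Two summands are independent unless they share $l\ge1$
indices. There are $O(n^{2k+2-l})$ such pairs, each with covariance
$O(\eps^{m(2k+1-l)})$. If $f$ is also supported in a fixed ball of radius $3\eps$,
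the covariances gain a factor $\eps^m$. Thus
\begin{equation}\label{eq:variance}
 \Var U\lesssim nN^{2k}\quad\text{in general},\qquad
 \Var U\lesssim N^{2k+1}\quad\text{in the localized case.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:consistency}]
On $\CG$, the operators $R$, $R^*$ and $\eps\delta^*$ are uniformly bounded by
Proposition~\ref{prop:stable}. By density we may assume that $\omega$ and $\omega'$
are smooth. We then estimate the expectations without the factor $\one_\CG$. Define
the bounded function
\[
 b(y):=\eps+\eps^{-m}\int_{M\cap B(y,4\eps)}|\rho(x)-\rho(y)|\,dx
 +\one_{\{\dist(y,\partial M)\le4\eps\}} .
\]
In the integrals below, we pass to the coordinates $z$, insert the leading terms of
\eqref{eq:Rexpansion} and \eqref{eq:kernel}, and replace each $\rho(x_i)$ by
$\rho(y)$. Compared with the trivial bound for the integral, this costs a factor
$O(b(y))$. Near $\partial M$ the same statement is just the trivial bound.

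\emph{Step 1: inner products.}
We have
\[
 \E(R\omega,R\omega')=\frac1{a_k\eps^{k(m+2)}}\int_{\ell(\sigma)\le\eps}
 R\omega(\sigma)\,R\omega'(\sigma)\prod_{i=0}^k\rho(x_i)\,dx_i .
\]
Fix $y=x_0$ and integrate over the other points. By \eqref{eq:window} and
\eqref{eq:moment}, the result is $\rho(y)^{k+1}\omega_y\cdot\omega'_y+O(b(y))$. So
the bias is $O(\|b\|_{L^1})$.

If $\partial M=\emptyset$ and $\rho$ is smooth, the bias is $O(\eps^2)$. In this
case $\Phi=\mathrm{id}$, and since $\varphi$ is even, $R\omega(\sigma)$ differs by
$O(\eps^{k+2})$ from the integral of $\pi^*\omega$ over the affine simplex
$\sigma$. That integral is a smooth function of $z_1,\dots,z_k$ and vanishes to
order $k$ at the origin. The whole integrand is thus its leading term, plus a
homogeneous polynomial of degree $2k+1$, plus $O(\eps^{2k+2})$. The odd polynomial
integrates to zero over the symmetric set $\{\ell(0,z_1,\dots,z_k)\le\eps\}$, and
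$\CW$ contributes $O(\eps^2)$ by \eqref{eq:window}.

The summands of $(R\omega,R\omega')$ are
$O(w_k\eps^{2k})=O(n^{-1}N^{-k})$. By \eqref{eq:variance}, the variance is
$O(1/n)$.

\emph{Step 2: the operator $R^*R$.}
By the definition of the inner products,
\[
 R^*R\omega(y)=\rho(y)^{-k-1}w_k\sum_{\sigma\in\Sigma_k}
 R\omega(\sigma)\,F_\sigma(y).
\]
We compute the mean of its product with a constant form $u$, using the variables
$z_0$ and $v$. The integral of the $dt$-factor in \eqref{eq:kernel} over $z_0$
equals $1/k!$ for every $v$. By \eqref{eq:window} and \eqref{eq:moment}, we get
$\E R^*R\omega(y)=\omega_y+O(b(y))$. The summands are
$O(w_k\eps^{2k-m})=O(N^{-k-1})$, so the variance is $O(1/N)$ by
\eqref{eq:variance}. Integration over $y$ gives
\begin{equation}\label{eq:step2}
 \E\|R^*R\omega-\omega\|^2\lesssim\|b\|_{L^2}^2+1/N .
\end{equation}

\emph{Step 3: the divergence.}
Let $k\ge1$. For $\tau=(x_1,\dots,x_k)\in\Sigma_{k-1}$,
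\[
 \delta^*R\omega(\tau)=(k+1)\frac{w_k}{w_{k-1}}
 \sum_{x_0:\ (x_0,\tau)\in\Sigma_k}R\omega(x_0,\tau),\qquad
 \frac{w_k}{w_{k-1}}\approx\frac1{N\eps^2}.
\]
Conditionally on $\tau=(X_1,\dots,X_k)$, the sum consists of $n-k$ independent
terms. Its variance is $O(N\eps^{2k})$, and its mean is $(n-k)I(\tau)$ with
\[
 I(\tau):=\int_{\ell(x_0,\tau)\le\eps}R\omega(x_0,\tau)\,\rho(x_0)\,dx_0 .
\]
Take $y=x_1$. The leading part of $I(\tau)$ is a multiple of
\[
 \int_{\ell(z_0,\dots,z_k)\le\eps}\omega_y(z_1-z_0,\dots,z_k-z_0)\,dz_0 ,
\]
and this integral vanishes. To see this, choose an affine $(k-1)$-plane in $\R^m$
that contains $z_1,\dots,z_k$. The integrand is affine in $z_0$ and zero on the
plane. Reflection through the plane therefore reverses its sign, while it preserves
the domain. It follows that
\[
 |I(\tau)|\lesssim\eps^{m+k}b(x_1)+\eps^k\kappa(\tau),
\]
where $\kappa(\tau)\lesssim\eps^m$ is the measure of the set of $z_0$ with
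$(z_0,\dots,z_k)\in\CW$. By \eqref{eq:window}, the integral of $\kappa^2$ over all
$\tau$ is $O(\eps^{km+m+2})$. The set of $\tau$ with $\ell(\tau)\le\eps$ has
measure $O(\eps^{(k-1)m})$, also when $x_1$ is fixed, and
$w_{k-1}n^k\approx\eps^{-(k-1)(m+2)}$. Consequently,
\begin{equation}\label{eq:step3}
 \eps^2\,\E\|\delta^*R\omega\|^2
 \lesssim\frac{\eps^2}{\eps^{2(k-1)}(N\eps^2)^2}
 \Bigl(N\eps^{2k}+N^2\eps^{2k}\|b\|_{L^2}^2+N^2\eps^{2k+2}\Bigr)
 \lesssim\frac1N+\|b\|_{L^2}^2 .
\end{equation}

\emph{Step 4: collecting the terms.}
Since $m\ge2$, we have $2n^{-1/2}\le\eps^2+(n\eps^2)^{-1}\le\eps^2+1/N$. For
measurable $\rho$, the Lebesgue differentiation theorem and dominated convergence
show that $b\to0$ in $L^1$ and $L^2$. For smooth $\rho$, both $\|b\|_{L^1}$ and
$\|b\|_{L^2}^2$ are $O(\eps)$, and $\|b\|_{L^2}^2=O(\eps^2)$ if
$\partial M=\emptyset$. Step 1, \eqref{eq:step2} and \eqref{eq:step3} now give both
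assertions.
\end{proof}

\section*{Conclusion}

The low spectrum of the Hodge Laplacians of a random Vietoris--Rips or \v{C}ech
complex converges, in every degree, to that of a de Rham complex in which $k$-forms
carry the weight $\rho^{k+1}$. The deterministic part of the proof is a localized
regular decomposition, which needs only upper and lower bounds on the number of
points in small balls. It reduces the problem to means and variances for finitely
many forms. Our estimates hold in probability and for a fixed eigenvalue index. We
do not claim that the rates are optimal.

\begin{thebibliography}{99}

\bibitem{AV} S.~Armstrong and R.~Venkatraman. Optimal convergence rates for the
spectrum of the graph Laplacian on Poisson point clouds. arXiv preprint, 2023.

\bibitem{AFW} D.~N. Arnold, R.~S. Falk, and R.~Winther. Finite element exterior
calculus: from Hodge theory to numerical stability. \emph{Bull. Amer. Math. Soc.},
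47:281--354, 2010.

\bibitem{BSSS} L.~Bartholdi, T.~Schick, N.~Smale, and S.~Smale. Hodge theory on
metric spaces. \emph{Found. Comput. Math.}, 12:1--48, 2012.

\bibitem{BN} M.~Belkin and P.~Niyogi. Convergence of Laplacian eigenmaps. In
\emph{Advances in Neural Information Processing Systems 19}, 2006.

\bibitem{BG} T.~Berry and D.~Giannakis. Spectral exterior calculus. \emph{Comm.
Pure Appl. Math.}, 73:689--770, 2020.

\bibitem{BIK} D.~Burago, S.~Ivanov, and Y.~Kurylev. A graph discretization of the
Laplace--Beltrami operator. \emph{J. Spectr. Theory}, 4:675--714, 2014.

\bibitem{CGT} J.~Calder and N.~Garc\'ia Trillos. Improved spectral convergence
rates for graph Laplacians on $\eps$-graphs and $k$-NN graphs. \emph{Appl. Comput.
Harmon. Anal.}, 60:123--175, 2022.

\bibitem{CMK} Y.-C. Chen, M.~Meil\u{a}, and I.~G. Kevrekidis. Helmholtzian
eigenmap: topological feature discovery and edge flow learning from point cloud
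data. arXiv preprint, 2021.

\bibitem{CW22} X.~Cheng and N.~Wu. Eigen-convergence of Gaussian kernelized graph
Laplacian by manifold heat interpolation. \emph{Appl. Comput. Harmon. Anal.},
61:132--190, 2022.

\bibitem{ChW} S.~H. Christiansen and R.~Winther. Smoothed projections in finite
element exterior calculus. \emph{Math. Comp.}, 77:813--829, 2008.

\bibitem{DP} J.~Dodziuk and V.~K. Patodi. Riemannian structures and triangulations
of manifolds. \emph{J. Indian Math. Soc.}, 40:1--52, 1976.

\bibitem{Eck} B.~Eckmann. Harmonische Funktionen und Randwertaufgaben in einem
Komplex. \emph{Comment. Math. Helv.}, 17:240--255, 1944/45.

\bibitem{GHV} D.~Gallistl, P.~Henning, and B.~Verf\"urth. Numerical homogenization
of H(curl)-problems. arXiv:1706.02966, 2017.

\bibitem{GGHS} N.~Garc\'ia Trillos, M.~Gerlach, M.~Hein, and D.~Slep\v{c}ev. Error
estimates for spectral convergence of the graph Laplacian on random geometric graphs
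toward the Laplace--Beltrami operator. \emph{Found. Comput. Math.}, 20:827--887,
2020.

\bibitem{GLV} N.~Garc\'ia Trillos, C.~Li, and R.~Venkatraman. Minimax rates for the
estimation of eigenpairs of weighted Laplace--Beltrami operators on manifolds. arXiv
preprint, 2025.

\bibitem{Lat} J.~Latschev. Vietoris--Rips complexes of metric spaces near a closed
Riemannian manifold. \emph{Arch. Math.}, 77:522--528, 2001.

\bibitem{LW} J.-P. Lerch and M.~Wahl. On empirical Hodge Laplacians under the
manifold hypothesis. arXiv preprint, 2025.

\bibitem{Lim} L.-H. Lim. Hodge Laplacians on graphs. \emph{SIAM Rev.},
62:685--715, 2020.

\bibitem{Man} T.~Mantuano. Discretization of Riemannian manifolds applied to the
Hodge Laplacian. \emph{Amer. J. Math.}, 130:1477--1508, 2008.

\bibitem{NSW} P.~Niyogi, S.~Smale, and S.~Weinberger. Finding the homology of
submanifolds with high confidence from random samples. \emph{Discrete Comput.
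Geom.}, 39:419--441, 2008.

\bibitem{Pen} M.~Penrose. \emph{Random Geometric Graphs}. Oxford University Press,
2003.

\bibitem{Sch} J.~Sch\"oberl. A posteriori error estimates for Maxwell equations.
\emph{Math. Comp.}, 77:633--649, 2008.

\bibitem{Schw} G.~Schwarz. \emph{Hodge Decomposition: A Method for Solving Boundary
Value Problems}. Lecture Notes in Mathematics 1607. Springer, 1995.

\bibitem{SW} A.~Singer and H.-T. Wu. Spectral convergence of the connection
Laplacian from random samples. \emph{Inf. Inference}, 6:58--123, 2017.

\bibitem{Weil} A.~Weil. Sur les th\'eor\`emes de de Rham. \emph{Comment. Math.
Helv.}, 26:119--145, 1952.

\bibitem{Whi} H.~Whitney. \emph{Geometric Integration Theory}. Princeton University
Press, 1957.

\end{thebibliography}
\end{document}
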